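\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\del}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\di}{\,\mathrm d}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\nm}[1]{\big\|#1\big\|}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Lcal}{\mathcal L}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\bZ}{\mathbf Z}

\begin{document}
\title{\bf\Large A sharp Gevrey threshold for two dimensional\\ semilinear wave--Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the system $-\Box w=F(v,\del v)$, $-\Box v+v=P(\del w)$ in two space dimensions, where $F$ and $P$ are arbitrary quadratic forms. If one of the forms is Lorentz invariant, we prove global existence and decay for small weighted Sobolev data. This removes the compact support assumption from a theorem of Dong and Wyatt. If neither form is Lorentz invariant, no polynomial bound on the highest-order energy is possible. Nevertheless, for all $F$ and $P$, small data of Gevrey class $3$ give global solutions with the same decay. The exponent $3$ is optimal: when $F=(\del_tv)^2$ and $P=(\del_tw)^2$, every Gevrey class $\sigma>3$ contains arbitrarily small, compactly supported data which blow up in finite time.
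\end{abstract}

\section{Introduction}
This paper concerns the Cauchy problem in $\RR^{1+2}$ for
\begin{equation}\label{eq:sys}
-\Box w=F(v,\del v),\qquad -\Box v+v=P(\del w),\qquad (w,\del_tw,v,\del_tv)(0)=(w_0,w_1,v_0,v_1),
\end{equation}
where $-\Box=\del_t^2-\Delta$ and
\[
F=F_0v^2+2F^\alpha v\,\del_\alpha v+F^{\alpha\beta}\del_\alpha v\,\del_\beta v,\qquad P=P^{\alpha\beta}\del_\alpha w\,\del_\beta w .
\]
The coefficients are real constants, symmetric in $\alpha,\beta$. Write $Q_0(\phi,\psi)=\del^\alpha\phi\,\del_\alpha\psi$. We call $F$ \emph{Lorentz invariant} if it is a combination of $v^2$ and $Q_0(v,v)$. We call $P$ Lorentz invariant if it is a multiple of $Q_0(w,w)$, that is, if it satisfies the null condition.

On free solutions, the $L^2$ norms of $F$ and $P$ decay in general like $t^{-1}$ and $t^{-1/2}$. In the terminology of Dong and Wyatt \cite{DW}, $F$ is critical and $P$ is below-critical. Their main theorem gives global solutions for $F=v^2$, arbitrary $P$, and small compactly supported Sobolev data. They remark that $Q_0(v,v)$ may be added to $F$, but that their highest-order energy estimate does not close for a general term $F^{\alpha\beta}\del_\alpha v\del_\beta v$.

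We treat all $F$ and $P$, with no assumption on supports. The obstruction met in \cite{DW} turns out to be a true instability, which can make small $C_c^\infty$ data blow up. Gevrey regularity of order $3$ suppresses it, and no weaker Gevrey class does.

\subsection{Previous Work}
\paragraph{Uncoupled equations.}
In two dimensions, small solutions of $-\Box w=(\del_tw)^2$ may blow up \cite{Agemi}. Small solutions of quadratic Klein-Gordon equations are global \cite{ST,OTT}. For quasilinear wave equations with null conditions, Alinhac \cite{Alinhac} proved global existence by means of the ghost weight.

\paragraph{Coupled equations.}
In three dimensions, Katayama's extension \cite{Katayama} of Georgiev's theorem \cite{Georgiev} gives small global solutions of \eqref{eq:sys} for all $F$ and $P$. In two dimensions the closest result besides \cite{DW} is due to Ma \cite{Ma}. It allows arbitrary $F$, and some further terms in the wave equation which we do not consider, but it assumes that $P$ is null and that the data are compactly supported. Ma indicates that the latter assumption should be removable in that setting. Other systems with null or divergence structure are studied in \cite{DuanMa,Zhang} and, without compact support, in \cite{Stingo,IS,Dong,DMY,Cheng}. We know of no earlier global existence or blow-up result for \eqref{eq:sys} when neither form is Lorentz invariant.

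\subsection{Main Statements and Difficulties}
We measure the data by
\[
D_k:=\sum_{|\gamma|\le k+1}\|\jx^{k+2}\del_x^\gamma(w_0,v_0)\|_{L^2}+\sum_{|\gamma|\le k}\|\jx^{k+2}\del_x^\gamma(w_1,v_1)\|_{L^2}.
\]

\begin{theorem}\label{thm1}
Suppose that $F$ or $P$ is Lorentz invariant. Let $N\ge10$ if $F=F_0v^2$, and $N\ge13$ otherwise. There are $\eps_0,C>0$ such that, if $D_N\le\eps<\eps_0$, then \eqref{eq:sys} has a global solution. With $r=|x|$, it satisfies
\begin{gather}
|w|\le C\eps,\qquad |\del w|\le \frac{C\eps}{(1+t+r)^{1/2}(1+|t-r|)^{1/2}},\qquad |v|+|\del v|\le\frac{C\eps}{1+t+r},\label{eq:decay}\\
\|\del(w,v)(t)\|_{H^N}\le C\eps(1+t).\label{eq:poly}
\end{gather}
Moreover $(v,\del_tv)$ scatters in $H^N\times H^{N-1}$ to a free Klein-Gordon solution.
\end{theorem}

For data supported in a fixed disc, $D_N$ is equivalent to the norm used in \cite{DW}. Integrating $\del_rw$ from the edge of the support then gives $|w|\lesssim\eps(1+|t-r|)^{1/2}(1+t)^{-1/2}$. Thus Theorem \ref{thm1} contains \cite[Theorem 1.1]{DW}, with the same $N$. Our main result drops the structural assumption.

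\begin{theorem}\label{thm2}
Let $F$ and $P$ be arbitrary and let $R\ge1$. There is $\eps_0>0$ such that, if $\eps<\eps_0$ and
\[
D_k\le\eps R^k k!^3\qquad\text{for all }k\ge0,
\]
then \eqref{eq:sys} has a global smooth solution. The conclusions of Theorem \ref{thm1} hold for every $N$, with $C$ depending on $N$.
\end{theorem}

This covers small multiples of any compactly supported data of Gevrey class $3$. The next two results show that the structural assumption of Theorem \ref{thm1} is necessary for \eqref{eq:poly}, and that the exponent in Theorem \ref{thm2} cannot be raised.

\begin{theorem}\label{thm3}
Suppose that neither $F$ nor $P$ is Lorentz invariant, and let $N\ge2$, $\eps>0$. There is $c>0$ with the following property. For every large $T$ there are smooth data, supported in the unit disc and with $D_N\le\eps$, whose solution exists on $[0,T]$ and satisfies
\[
\|\del(w,v)(T)\|_{H^N}\ge\exp(cT^{1/4}).
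\]
\end{theorem}

\begin{theorem}\label{thm4}
Let $\sigma>3$ and $\eps>0$. There are radial data, supported in the unit disc and with $D_k\le\eps k!^\sigma$ for all $k\ge0$, for which the solution of
\begin{equation}\label{eq:blow}
-\Box w=(\del_tv)^2,\qquad-\Box v+v=(\del_tw)^2
\end{equation}
blows up in finite time.
\end{theorem}

We prove blow-up only for \eqref{eq:blow}, and not for every system in Theorem \ref{thm3}.

\paragraph{Loss of regularity.}
The following heuristic explains the exponent. Near the light cone $\del w\sim t^{-1/2}$, and $v\approx P(\del w)\sim t^{-1}$. A perturbation of very high frequency does not feel the mass. Its two amplitudes obey $A'=aB$, $B'=bA$ along outgoing rays, with $a\sim t^{-1}$ and $b\sim t^{-1/2}$. Where $ab>0$ they grow at the rate $t^{-3/4}$. At frequency $\lambda$ the mass detunes the two fields by $\lambda^{-1}$, so the growth stops at $t\sim\lambda^{4/3}$. The total amplification is $\exp(c\lambda^{1/3})$. Lorentz invariance of $F$ or $P$ removes $a$ or $b$.

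\paragraph{Novelties in the proof.}
As in \cite{DW}, we use the variable $V=v-P(\del w)$, whose equation gains decay but loses a derivative. For Theorem \ref{thm2} we estimate the energy of order $k$ through $v$ until time $k^4$, and through $V$ afterwards. In Gevrey class $3$ the lost derivative costs a factor $k^3$. Apart from a harmless $t^{-1}$, the resulting growth rate is $\min(t^{-3/4},k^3t^{-3/2})$. Its integral is $6k$, so only the Gevrey radius is affected. Time-dependent Gevrey weights, and the gain of radius in the low-order factor of a product, are ideas familiar from Landau damping \cite{MV,BMM}.

For Theorem \ref{thm1} we work on flat slices. We pair two weights in $t-r$ so that the ghost weight term of the Klein-Gordon field controls the source of the wave equation. The use of Alinhac's weight for Klein-Gordon fields comes from \cite{Dong}, and the use of a weight in $t-r$ to offset growth at the highest order comes from \cite{DW}.

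For Theorem \ref{thm4} we perturb a solution given by Theorem \ref{thm2} in a thin null strip. An exponential weight across the strip makes the mass term negligible. Once the unstable mode has grown, the signs of the nonlinearities force blow-up.

\paragraph{Outline.}
Sections \ref{sec:prelim} and \ref{sec:tools} contain notation and general estimates. Theorems \ref{thm1} and \ref{thm2} are proved together in Section \ref{sec:global}, and Theorems \ref{thm3} and \ref{thm4} in Section \ref{sec:inst}.

\section{Preliminaries}\label{sec:prelim}
Indices are raised and lowered with $\operatorname{diag}(-1,1,1)$, and $x^0=t\ge0$. We set
\[
\tau=1+t,\qquad\tau_+=1+t+r,\qquad\tau_-=1+|t-r|.
\]
The letter $Z$ stands for the six vector fields $\del_\alpha$, $L_a=x_a\del_t+t\del_a$ and $\Omega=x_1\del_2-x_2\del_1$. They commute with $\Box$, and $[Z,\del_\alpha]$ is a constant combination of the $\del_\beta$. We also use the scaling field $L_0=t\del_t+r\del_r$ and the good derivatives $G_a=\del_a+(x_a/r)\del_t$.

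\paragraph{Standard notation.}
For a word $I$ in six letters, $Z^I$ is the corresponding product of vector fields. We write $Z^kg$ and $Z^{\le k}g$ for the arrays of all $Z^Ig$ with $|I|=k$ and $|I|\le k$. The Euclidean norm of an array is $|\cdot|$, and $\|\cdot\|$ is the norm of $L^2(\RR^2)$ at a fixed time. In Sections \ref{sec:prelim} and \ref{sec:tools}, functions are smooth in $t\in[0,\infty)$ with values in the Schwartz space.

We use the standard local theory for \eqref{eq:sys} in $H^{N+1}\times H^N$, $N\ge2$. Solutions are unique and propagate with speed at most one. They continue, with their initial regularity, as long as $(v,\del v,\del w)$ stays bounded.

\subsection{Semilinear null structure}
We have $ZQ_0(\phi,\psi)=Q_0(Z\phi,\psi)+Q_0(\phi,Z\psi)$. The following inequalities are well known; for \eqref{eq:hess} compare \cite{KS,K93}.

\begin{lemma}
Pointwise,
\begin{gather}
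|Q_0(\phi,\psi)|\lesssim|G\phi||\del\psi|+|\del\phi||G\psi|,\label{eq:null}\\
\tau_+|G\phi|\lesssim\tau_-|\del\phi|+|Z\phi|,\qquad\tau_-|\del\phi|\lesssim|L_0\phi|+|Z\phi|,\label{eq:good}\\
\tau_-|\del^2\phi|\lesssim|Z\del\phi|+\tau_+|\Box\phi|,\qquad\tau_+|\Box\phi|\lesssim\tau_-|Z\del\phi|.\label{eq:hess}
\end{gather}
\end{lemma}
\begin{proof}
For \eqref{eq:null}, substitute $\del_a=G_a-(x_a/r)\del_t$. Next let $\Omega_{\alpha\beta}=x_\alpha\del_\beta-x_\beta\del_\alpha$, which is $0$, $\pm L_a$ or $\pm\Omega$. The bounds \eqref{eq:good} follow from
\[
tG_a=L_a+(t-r)\tfrac{x_a}r\del_t,\quad rG_a=L_a-(t-r)\del_a,\quad(r^2-t^2)\del_\alpha=x_\alpha L_0+x^\mu\Omega_{\mu\alpha}.
\]
Both bounds \eqref{eq:hess} follow from $|\del^2\phi|\le|Z\del\phi|$ and
\[
x_\alpha x_\beta\Box\phi=(r^2-t^2)\del_\alpha\del_\beta\phi+x^\mu\Omega_{\alpha\mu}\del_\beta\phi+x_\alpha\Omega_{\beta\mu}\del^\mu\phi.\qedhere
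\]
\end{proof}

\section{Auxiliary tools}\label{sec:tools}
The linear estimates of this section hold for arrays of functions, with the same constants. For the energy estimate one sums the energy identity over the components. For the pointwise estimates one takes the scalar product with a constant unit vector. Infinite arrays are handled by truncation.

\subsection{Weighted energy estimates}
\begin{proposition}[cf.\ \cite{Alinhac,Dong}]\label{prop:energy}
Let $\varpi>0$ be a nonincreasing Lipschitz function of $t-r$. If $-\Box\phi+m^2\phi=f$ with $m\in\{0,1\}$, then
\[
\|\varpi(\del\phi,m\phi)(t)\|+\Big(\int_0^t\nm{|\varpi\varpi'|^{1/2}(G\phi,m\phi)}^2\di t'\Big)^{1/2}\lesssim\|\varpi(\del\phi,m\phi)(0)\|+\int_0^t\|\varpi f\|\di t'.
\]
\end{proposition}
\begin{proof}
Multiplying by $2\varpi^2\del_t\phi$ gives
\[
\frac{\mathrm d}{\mathrm dt}\|\varpi(\del\phi,m\phi)\|^2+2\int|\varpi\varpi'|\big(|G\phi|^2+m^2\phi^2\big)\di x=2\int\varpi^2f\,\del_t\phi\di x.
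\]
Integrate in time and apply the Cauchy--Schwarz inequality.
\end{proof}

Fix $\delta=1/10$. Besides $\varpi=1$, we use the three weights
\[
\omega=\begin{cases}\tau_-^{-\delta},&r\le t,\\ \tau_-^{1/2},&r\ge t,\end{cases}\qquad\omega_0=\tau_-^{-1/2}\omega,\qquad\bar\omega=\max(\omega,1).
\]
Each is admissible in Proposition \ref{prop:energy}, and
\begin{equation}\label{eq:weights}
|\omega\omega'|\ge\delta\omega_0^2,\qquad\omega_0\le\min(1,\omega),\qquad\tau_-^{-1/2}\le\tau_-^{-1/2}\bar\omega\le\tau^\delta\omega_0.
\end{equation}

\subsection{Commutator and product estimates}
For $k\in\mathbb N\cup\{\infty\}$ and $R\ge1$ define
\[
\bZ_{k,R}\,g=\Big(\frac{Z^Ig}{R^{|I|}|I|!^3}\Big)_{|I|\le k},\qquad|g|_{k,R}=|\bZ_{k,R}\,g|,\qquad|g|^G_{k,R}=|G\bZ_{k,R}\,g|.
\]
Since all words are included, $|Z\bZ_{k,R}\,g|=|Zg|_{k,R}$.

\begin{lemma}\label{lem:prod}
Write $\sharp=(k,R)$ and $\flat=(\lfloor k/2\rfloor,3R)$. The arrays $\del\bZ_\sharp g$ and $\bZ_\sharp\del g$ are images of one another under bounded linear maps with constant coefficients. Moreover
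\begin{gather}
|gh|_\sharp\lesssim|g|_\flat|h|_\sharp+|g|_\sharp|h|_\flat,\qquad|Q_0(g,g)|_\sharp\lesssim|g|^G_\flat|\del g|_\sharp+|\del g|_\flat|g|^G_\sharp,\label{eq:prod}\\
\tau_+|g|^G_\sharp\lesssim\tau_-|\del g|_\sharp+|Zg|_\sharp,\qquad\tau_-|\del^2g|_\sharp\lesssim|Z\del g|_\sharp+\tau_+|\Box g|_\sharp,\label{eq:hess2}\\
\tau_+|\Box(\del_\alpha g\,\del_\beta g)|_\sharp\lesssim\Lambda_\flat\Lambda_\sharp,\quad\text{where }\Lambda_\bullet=|Z^{\le1}\del g|_\bullet+\tau_+|Z^{\le1}\Box g|_\bullet.\label{eq:boxprod}
\end{gather}
All bounds are uniform in $k$ and $R$.
\end{lemma}
\begin{proof}
Move $\del$ through a word of length $l$. At each letter it either passes, or absorbs the letter in a commutator and remains a translation. The terms in which $j$ letters are absorbed define a constant linear map of norm at most $\binom ljC^j$. With the weights of $\bZ_\sharp$, this norm becomes at most $\binom lj^{-2}C^jR^{-j}j!^{-3}\le C^j/j!^3$. Summing in $j$ proves the first claim.

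By Leibniz's rule,
\[
\frac{|Z^l(gh)|}{R^ll!^3}\le\sum_{j=0}^l\binom lj^{-2}\frac{|Z^jg|}{R^jj!^3}\,\frac{|Z^{l-j}h|}{R^{l-j}(l-j)!^3}.
\]
For $j\le l/2$ we have $\binom lj\ge2^j$, so the first two factors have product at most $(3/4)^j|g|_\flat$. The terms with $j>l/2$ are symmetric. Young's inequality for sequences gives the first bound in \eqref{eq:prod}. The second follows in the same way from \eqref{eq:null}. It also holds for an array $g$, with $Q_0(g,g)$ the array of all $Q_0(g_i,g_j)$.

For \eqref{eq:hess2}, apply \eqref{eq:good} and \eqref{eq:hess} to $\bZ_\sharp g$ and use the first claim. These bounds imply $\tau_+|\del g|^G_\bullet+|\del^2g|_\bullet\lesssim\Lambda_\bullet$. Hence \eqref{eq:boxprod} follows from \eqref{eq:prod} and
\[
\Box(\del_\alpha g\,\del_\beta g)=2Q_0(\del_\alpha g,\del_\beta g)+\del_\alpha\Box g\,\del_\beta g+\del_\alpha g\,\del_\beta\Box g.\qedhere
\]
\end{proof}

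\subsection{Pointwise Estimates}
We use the Sobolev inequality on a disc $B$ of radius $\varrho$,
\begin{equation}\label{eq:disc}
\|\psi\|_{L^\infty(B)}\lesssim\varrho^{-1}\|\psi\|_{L^2(B)}+\varrho\|\nabla^2\psi\|_{L^2(B)}.
\end{equation}
The Sobolev inequality on the circle and integration in $r$ also give, for $p\in\{1,2\}$,
\begin{equation}\label{eq:radial}
|x|^p|\psi(x)|^2\lesssim\sum_{j\le1}\int_{|y|\ge|x|}|y|^{p-1}|\Omega^j\psi||\del_r\Omega^j\psi|\di y.
\end{equation}

\begin{lemma}\label{lem:sob}
We have $\tau_+^{1/2}|\psi|\lesssim\|Z^{\le2}\psi\|+\|\tau_-\del^2\psi\|$.
\end{lemma}
\begin{proof}
If $r\ge t/4$ or $t\le4$, use \eqref{eq:radial} with $p=1$ and $H^2\subset L^\infty$. Otherwise use \eqref{eq:disc} on the disc of radius $\sqrt t/2$ about $x$, on which $\tau_-\ge t/2$.
\end{proof}

Inside the light cone, the next estimate is Klainerman's hyperboloidal argument \cite{K85,Hormander}.

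\begin{proposition}\label{prop:KG}
If $-\Box\phi+\phi=f$, then $\tau_+|\phi|\lesssim K$, where
\[
K=\|\bar\omega Z^{\le2}(\phi,\del\phi)(0)\|+\int_0^\infty\|\bar\omega Z^{\le2}f\|\di t+\sup_{t\ge0}\|\tau_+Z^{\le1}f\|.
\]
\end{proposition}
\begin{proof}
Proposition \ref{prop:energy} gives $\|\bar\omega Z^{\le2}(\phi,\del\phi)\|\lesssim K$ at all times. In particular $|\phi|\lesssim K$.

Let $|x_0|<t_0$, and let $\mathcal H=\{t=\sqrt{s^2+r^2}\}$ be the hyperboloid through $(t_0,x_0)$. For $|I|\le2$, integrate the unweighted energy identity for $Z^I\phi$ over $0\le t\le\min(t_1,\sqrt{s^2+r^2})$. The flux through $t=t_1$ is nonnegative, and the flux density through $\mathcal H$ is at least $|Z^I\phi|^2$. Letting $t_1\to\infty$, we get $\int_{\mathcal H}|Z^{\le2}\phi|^2\di x\lesssim K^2$. The function $\psi(x)=\phi(\sqrt{s^2+r^2},x)$ satisfies $t^2\del_a\del_b\psi=L_aL_b\phi-(x_a/t)L_b\phi$. On the disc of radius $t_0/2$ about $x_0$ we have $t\simeq t_0$, so \eqref{eq:disc} gives $t_0|\phi(t_0,x_0)|\lesssim K$.

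In the region $r\ge t$ we have $\bar\omega=\tau_-^{1/2}$. For $j\le1$, the equation $\Omega^j\phi=\Box\Omega^j\phi+\Omega^jf$ and \eqref{eq:hess} give
\[
\|r\tau_-^{-1/2}\Omega^j\phi\|_{L^2(r\ge t)}\lesssim\|\bar\omega Z\del\Omega^j\phi\|+\|\tau_+\Omega^jf\|\lesssim K.
\]
Also $\|\tau_-^{1/2}\del_r\Omega^j\phi\|_{L^2(r\ge t)}\lesssim K$. Now \eqref{eq:radial} with $p=2$ gives $r|\phi|\lesssim K$.
\end{proof}

The last estimate extends those of \cite{Ma,DW} to sources which are not supported in a cone and are larger near $r=t$. The integration along rays in its proof is classical; see \cite{Lindblad}.

\begin{proposition}\label{prop:wave}
Let $-\Box\phi=f$, with $\|\jx^2Z^{\le4}\phi(0)\|\le1$ and $|Z^{\le2}f|\le\tau_+^{-7/4}\tau_-^{-1/4}$. Then
\[
|\phi|+\tau_+|G\phi|+(\tau_+\tau_-)^{1/2}|\del\phi|\lesssim1.
\]
Along each outgoing radial null ray, $r^{1/2}\del_t\phi$ converges, with error $O(t^{-1/4})$.
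\end{proposition}
\begin{proof}
We first show that $|Z^{\le2}\phi|\lesssim1$. By the Fourier transform, a free wave with data $(\phi_0,\phi_1)$ is bounded by a multiple of $\|\phi_0\|_{H^2}+\|\phi_1\|_{H^1}+\|\phi_1\|_{L^1}$. It remains to bound the Duhamel term. Its kernel at time $s$ is a multiple of
\[
E(y)=\big((t-s)^2-|x-y|^2\big)_+^{-1/2}\le(t-s)^{-1/2}(t-s-|x-y|)_+^{-1/2}.
\]
Each circle centred at $x$ meets the disc $\{|y|\le\varrho\}$ in an arc of length $O(\varrho)$. The radii of the circles that meet it fill an interval of length at most $2\varrho$. Therefore
\[
\|E\|_{L^{3/2}(|y|\le\varrho)}\lesssim(t-s)^{-1/2}\varrho^{5/6}.
\]
Split the plane into the disc $|y|\le\varrho=2s$ and the annuli $\varrho/2<|y|\le\varrho$ with $\varrho=2^js$, $j\ge2$. On each piece, $(s+|y|)^{-7/4}|s-|y||^{-1/4}$ has $L^3$ norm $O(\varrho^{-4/3})$. By H\"older's inequality and summation in $\varrho$, the Duhamel term is at most $C\int_0^t(t-s)^{-1/2}s^{-1/2}\di s=C\pi$.

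Next, we have
\[
(L_0+1)L_0\phi=(L_1^2+L_2^2-\Omega^2)\phi+(t^2-r^2)f=O(1).
\]
Since $g(t,x)=\int_0^1((L_0+1)g)(st,sx)\di s$ for every smooth $g$, it follows that $|L_0\phi|\lesssim1$. By \eqref{eq:good}, $\tau_-|\del\phi|+\tau_+|G\phi|\lesssim1$. This proves the estimate where $\tau_+\le8\tau_-$.

Where $\tau_+\ge8\tau_-$ we have $t\simeq r\simeq\tau_+$. There $\chi=(\del_t-\del_r)(r^{1/2}\phi)=2r^{1/2}\del_t\phi+O(r^{-1/2})$ satisfies
\[
(\del_t+\del_r)\chi=r^{1/2}f+r^{-3/2}(\Omega^2\phi+\phi/4)=O(\tau_+^{-5/4}\tau_-^{-1/4}).
\]
On $\tau_+=8\tau_-$ we already know that $|\chi|\lesssim\tau_-^{-1/2}$. Integration along outgoing rays extends this bound to the whole region and gives the convergence. Finally, $|\del\phi|\lesssim|\del_t\phi|+|G\phi|$.
\end{proof}

\section{Global Existence}\label{sec:global}
We treat three cases at once:
\begin{itemize}
\item[(A)] Theorem \ref{thm1} with $F$ Lorentz invariant;
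\item[(B)] Theorem \ref{thm1} with $P$ Lorentz invariant;
\item[(C)] Theorem \ref{thm2}, for which we set $N=13$.
\end{itemize}
Let $d=0$ if $F=F_0v^2$, and $d=1$ otherwise. Put $N_1=N-3-d$ and $N_2=N-5-d$. Since $N\ge10+3d$,
\begin{equation}\label{eq:count}
\lfloor N/2\rfloor+d\le N_2,\qquad\lfloor(N-1)/2\rfloor+1\le N_2.
\end{equation}
We assume for now that the data are Schwartz functions. This is automatic in case (C).

\subsection{The iteration and preliminary estimates}
Proposition \ref{prop:KG} needs a source defined for all times, so we use a global iteration, as in \cite{Dong}. Set $f^0=0$, and solve successively, with the given data,
\[
-\Box w^i=f^i,\qquad-\Box v^i+v^i=P(\del w^i),\qquad f^{i+1}:=F(v^i,\del v^i).
\]
The equations are linear, so all iterates are global and Schwartz in $x$. Constants below may depend on $F,P,N,R$, but not on $i$, $k$ or $\eps$.

\begin{lemma}\label{lem:data}
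For small $\eps$, and $g=w^i$ or $g=v^i$, we have $\nm{\jx^2|(g,\del g)|_\sharp(0)}\lesssim\eps$. Here $\sharp=(N,1)$ in cases (A) and (B), and $\sharp=(\infty,R_*)$ in case (C), for some $R_*\ge1$ depending only on $R$.
\end{lemma}
\begin{proof}
In cases (A) and (B), put $R=1$ and consider only derivatives of order at most $N+1$. With $\tilde\del=(\del_t/4,\nabla)$, let
\[
[g]_k=\max_{|\gamma|\le k}\|\jx^{k+1}\tilde\del^\gamma g(0)\|,\qquad k\ge1.
\]
We claim that $[g]_k\le2\eps R^kk!^3$, by induction along the list $w^0,v^0,w^1,\dots$. The source in the equation for $g$ is zero, or is quadratic in $(h,\del h)$, where $h$ precedes $g$ in the list.

The terms of $[g]_k$ with at most one time derivative are bounded by $D_{k-1}$. In the others we use the equation, whose linear part contributes at most $\frac3{16}[g]_k$ and is absorbed. In the source we put the factor with fewer derivatives in $L^\infty$, using $H^2\subset L^\infty$. This gives
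\[
[g]_k\le D_{k-1}+C\sum_{0\le j\le(k-2)/2}\binom kj(j+1)^2[h]_{j+3}[h]_{k-1-j}.
\]
By induction and $\binom kj\ge2^j$, the sum is at most $4\eps^2R^{k+2}k!^3\sum_j(j+3)^{11}4^{-j}$. The claim follows for small $\eps$.

Expand a word $Z^I$ of length $k$. Each letter differentiates either the function or a monomial coefficient of degree at most $k$. Hence, at $t=0$,
\[
|Z^I\phi|\le4^k\sum_{l\le k}k^{k-l}\jx^l\max_{|\gamma|=l}|\del^\gamma\phi|.
\]
Since $k^{k-l}l!^3\le e^kk!^3$, we obtain $\|\jx^2Z^k(g,\del g)(0)\|\le\eps(CR)^{k+1}k!^3$. Take $R_*=2CR$.
\end{proof}

For integers $0\le n\le N$ define
\[
|g|_n=|g|_{n,1}\quad\text{in cases (A), (B)},\qquad|g|_n=|g|_{\infty,(3-n/N)R_*}\quad\text{in case (C)}.
\]
Define $\bZ_n$ and $|g|_n^G$ likewise. In every case these norms increase with $n$, and $|Zg|_n\lesssim|g|_{n+1}$ for $n<N$. The norm $|\cdot|_\flat$ associated with $|\cdot|_n$ in Lemma \ref{lem:prod} is at most $|\cdot|_{\lfloor n/2\rfloor}$. The lower-order estimates are therefore identical in the three cases.

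In case (C) we also need the truncated norms $|g|_{(k)}=|g|_{k,R_*}$, $k\ge1$. Their associated norm $|\cdot|_\flat$ is at most $|\cdot|_0$, and
\begin{equation}\label{eq:loss}
|Z^{\le1}g|_{(k)}\lesssim k^3|g|_{(k+1)}.
\end{equation}
We pair them with the weights
\[
\rho_k(\tau)=1+\min(\tau^{1/4},k^3\tau^{-1/2}),\qquad\Phi_k(\tau)=\exp\Big(\delta\int_1^\tau\rho_k(s)\frac{\mathrm ds}s\Big).
\]
The function $\min(s^{-3/4},k^3s^{-3/2})$ increases with $k$, and its integral over $(0,\infty)$ is $6k$. Hence
\begin{equation}\label{eq:Phi}
\rho_k\le1+k,\qquad\rho_{k+1}\le8\rho_k,\qquad\Phi_k\le e^{6\delta k}\tau^\delta,\qquad\Phi_{k+1}\le e^{6\delta}\Phi_k.
\end{equation}

The induction hypothesis is that $f=f^i$ satisfies, for all $t\ge0$,
\begin{equation}\label{eq:Hlow}
|f|_{N_1}\le\eps\tau_+^{-7/4}\tau_-^{-1/4},\qquad\nm{\tau_+|f|_{N-1}}\le\eps,
\end{equation}
together with the highest-order bound
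\begin{subequations}\label{eq:Htop}
\begin{align}
\int_0^t\nm{\tau_+\omega_0|f|_N}^2\di t'&\le\eps^2\tau^{1+2\delta}&&\text{in case (A)},\label{eq:HA}\\
\nm{\tau_+\omega|f|_N}&\le\eps\tau^\delta&&\text{in case (B)},\label{eq:HB}\\
\nm{\tau_+|f|_{(k)}}&\le\eps\rho_k\Phi_k\quad\text{for all }k\ge1&&\text{in case (C)}.\label{eq:HC}
\end{align}
\end{subequations}
This is trivial for $i=0$. We assume it for some $i$ and write $w=w^i$, $v=v^i$, $f^+=f^{i+1}$. We will show that $f^+$ satisfies it with $C\eps^2$ in place of $\eps$.

Up to a constant, \eqref{eq:HA} holds in all three cases. In case (B) this follows from $\omega_0\le\omega$. In case (C) it follows from $|f|_N\lesssim\sum_k2^{-k}|f|_{(k)}$, \eqref{eq:Phi} and $e^{6\delta}<2$. The Cauchy--Schwarz inequality on dyadic time intervals then gives
\begin{equation}\label{eq:fint}
\int_0^t\nm{\omega_0|f|_N}\di t'\lesssim\eps\tau^\delta,\qquad\int_0^\infty\tau^{-3/2+\delta}\nm{\tau_+\omega_0|f|_N}\di t\lesssim\eps.
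\end{equation}

\subsection{Lower-order estimates}
\subsubsection{Wave component}
\begin{lemma}
We have
\begin{gather}
\nm{\omega_0|\del w|_N}\lesssim\eps\tau^\delta,\qquad\nm{|\del w|_{N-1}}\lesssim\eps\log(1+\tau),\label{eq:wL2}\\
|w|_{N_2}+\tau_+|w|^G_{N_2}+(\tau_+\tau_-)^{1/2}|\del w|_{N_2}\lesssim\eps,\label{eq:wsharp}\\
|\del w|_{N-3}\lesssim\eps\tau_+^{-1/2}\log(1+\tau).\label{eq:wrough}
\end{gather}
\end{lemma}
\begin{proof}
Lemma \ref{lem:data} controls all initial terms. Proposition \ref{prop:energy}, with the weights $\omega_0$ and $1$, gives \eqref{eq:wL2} by \eqref{eq:fint} and \eqref{eq:Hlow}. Proposition \ref{prop:wave}, applied to $\bZ_{N_2}w$, gives \eqref{eq:wsharp} because $N_2+2=N_1$. By \eqref{eq:hess2}, \eqref{eq:wL2} and \eqref{eq:Hlow}, we have $\nm{\tau_-|\del^2w|_{N-2}}\lesssim\eps\log(1+\tau)$. Lemma \ref{lem:sob}, applied to $\bZ_{N-3}\del w$, now gives \eqref{eq:wrough}.
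\end{proof}

\subsubsection{Klein-Gordon component}
The function $V=v-P(\del w)$ solves
\[
-\Box V+V=\Ncal:=\Box\big(P(\del w)\big).
\]
By \eqref{eq:wsharp} and \eqref{eq:Hlow}, $|\del w|_{N_2}+\tau_+|f|_{N_2}\lesssim\eps(\tau_+\tau_-)^{-1/2}$. Lemma \ref{lem:prod} and \eqref{eq:count} therefore give
\begin{align}
|P(\del w)|_n&\lesssim\eps(\tau_+\tau_-)^{-1/2}|\del w|_n,&&n\le N,\label{eq:P}\\
|\Ncal|_n&\lesssim\eps\tau_+^{-3/2}\tau_-^{-1/2}\big(|\del w|_{n+1}+\tau_+|f|_{n+1}\big),&&n\le N-1.\label{eq:N}
\end{align}

\begin{lemma}\label{lem:v}
We have
\[
\nm{|(v,\del v)|_{N-1}}\lesssim\eps,\qquad|V|_{N-3}+|v|_{N_2}\lesssim\eps\tau_+^{-1},\qquad|v|_{N-3}\lesssim\eps\tau_+^{-3/4}\tau_-^{-1/4}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:N}, \eqref{eq:weights}, \eqref{eq:wL2} and \eqref{eq:fint},
\begin{equation}\label{eq:Nint}
\int_0^\infty\nm{\bar\omega|\Ncal|_{N-1}}\di t\lesssim\eps\int_0^\infty\tau^{-3/2+\delta}\Big(\nm{\omega_0|\del w|_N}+\nm{\tau_+\omega_0|f|_N}\Big)\di t\lesssim\eps^2.
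\end{equation}
Similarly, \eqref{eq:N} with $n=N-2$ gives $\nm{\tau_+|\Ncal|_{N-2}}\lesssim\eps^2\tau^{-1/2}\log(1+\tau)$, and \eqref{eq:P} gives
\begin{equation}\label{eq:vV}
\nm{\bar\omega|v-V|_N}\lesssim\eps^2\tau^{-1/2+2\delta}.
\end{equation}
At $t=0$, this and Lemma \ref{lem:data} control the data of $V$. Proposition \ref{prop:energy} yields $\nm{|(V,\del V)|_{N-1}}\lesssim\eps$, and the first claim follows from \eqref{eq:vV}. Proposition \ref{prop:KG}, applied to $\bZ_{N-3}V$, yields $|V|_{N-3}\lesssim\eps\tau_+^{-1}$. Finally, \eqref{eq:P}, \eqref{eq:wsharp} and \eqref{eq:wrough} give
\[
|v-V|_{N_2}\lesssim\eps^2\tau_+^{-1},\qquad|v-V|_{N-3}\lesssim\eps^2\tau_+^{-1}\tau_-^{-1/2}\log(1+\tau).
\]
These imply the remaining claims.
\end{proof}

By \eqref{eq:count}, the low-order factor in $f^+$ is always bounded by $C|v|_{N_2}\lesssim\eps\tau_+^{-1}$. Since $N_1+d=N-3$, we get
\begin{equation}\label{eq:fplus}
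|f^+|_{N_1}\lesssim\eps^2\tau_+^{-7/4}\tau_-^{-1/4},\qquad\tau_+|f^+|_\sharp\lesssim\eps|(v,\del v)|_\sharp.
\end{equation}
Here $|\cdot|_\sharp$ is any of the norms $|\cdot|_n$ or, in case (C), $|\cdot|_{(k)}$. In view of Lemma \ref{lem:v}, $f^+$ satisfies \eqref{eq:Hlow} with $C\eps^2$ in place of $\eps$.

\subsection{Highest-order estimates}
\begin{lemma}
In cases (A) and (B), $f^+$ satisfies \eqref{eq:Htop} with $C\eps^2$ in place of $\eps$. Moreover $\nm{\omega|(v,\del v)|_N}\lesssim\eps\tau^{1/2+\delta}$.
\end{lemma}
\begin{proof}
\emph{Case (A).} By \eqref{eq:P} and \eqref{eq:wL2}, $\nm{\omega|P(\del w)|_N}\lesssim\eps^2\tau^{-1/2+\delta}$. Proposition \ref{prop:energy} and \eqref{eq:weights} give
\begin{equation}\label{eq:ghost}
\nm{\omega|(v,\del v)|_N}^2+\int_0^t\nm{\omega_0(|v|_N+|v|_N^G)}^2\di t'\lesssim\eps^2\tau^{1+2\delta}.
\end{equation}
If $Q_0(v,v)$ occurs in $F$, then $d=1$, and \eqref{eq:hess2} gives $|v|^G_{\lfloor N/2\rfloor}\lesssim\tau_-\tau_+^{-1}|v|_{N_2}\lesssim\eps\tau_-\tau_+^{-2}$. Also $\omega_0\tau_-\tau_+^{-1}\le\tau^{-1/2}\omega$. So \eqref{eq:prod} yields
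\[
\tau_+\omega_0|f^+|_N\lesssim\eps\omega_0\big(|v|_N+|v|_N^G\big)+\eps\tau^{-1/2}\omega|\del v|_N.
\]
Square, integrate, and use \eqref{eq:ghost}.

\emph{Case (B).} Proposition \ref{prop:energy} and \eqref{eq:HB} give
\[
\nm{\omega|\del w|_N}^2+\int_0^t\nm{\omega_0|w|_N^G}^2\di t'\lesssim\eps^2\tau^{2\delta}.
\]
By \eqref{eq:prod} and \eqref{eq:wsharp},
\[
\omega|Q_0(w,w)|_N\lesssim\eps\tau^{-1}\omega|\del w|_N+\eps\tau^{-1/2}\omega_0|w|_N^G.
\]
The Cauchy--Schwarz inequality on dyadic intervals gives $\int_0^t\nm{\omega|P(\del w)|_N}\di t'\lesssim\eps^2\tau^\delta$. Hence $\nm{\omega|(v,\del v)|_N}\lesssim\eps\tau^\delta$, and we conclude by \eqref{eq:fplus}.
\end{proof}

\begin{proposition}\label{prop:gevrey}
In case (C), uniformly in $k\ge1$,
\[
\nm{|\del w|_{(k)}}\lesssim\eps\Phi_k,\qquad\nm{|(v,\del v)|_{(k)}}\lesssim\eps\rho_k\Phi_k.
\]
Consequently $f^+$ satisfies \eqref{eq:HC} with $C\eps^2$ in place of $\eps$.
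\end{proposition}
\begin{proof}
We have $\int_1^\tau\rho_k\Phi_k\,\mathrm ds/s\le\delta^{-1}\Phi_k(\tau)$. So the bound for $w$ follows from \eqref{eq:HC} and the unweighted energy estimate. By Lemma \ref{lem:prod} and \eqref{eq:wsharp}, it implies
\begin{equation}\label{eq:Pk}
\nm{|P(\del w)|_{(k)}}\lesssim\eps^2\tau^{-1/2}\Phi_k.
\end{equation}

Suppose that $\tau\le k^4$, so that $\rho_k=1+\tau^{1/4}$. The energy estimate for $v$ gives
\[
\nm{|(v,\del v)|_{(k)}}\lesssim\eps+\eps^2\int_1^\tau s^{-1/2}\Phi_k\di s\le\eps+\eps^2\tau^{1/4}\int_1^\tau\rho_k\Phi_k\frac{\mathrm ds}s\lesssim\eps\rho_k\Phi_k.
\]

Suppose now that $\tau\ge k^4$, so that $\rho_k=1+q$ with $q=k^3\tau^{-1/2}$. Apply \eqref{eq:loss}, then \eqref{eq:Pk} at order $k+1$, then \eqref{eq:Phi}. This gives
\begin{equation}\label{eq:switch}
\nm{|Z^{\le1}(v-V)|_{(k)}}\lesssim\eps^2q\,\Phi_{k+1}\lesssim\eps^2\rho_k\Phi_k.
\end{equation}
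In the same way, \eqref{eq:boxprod} gives
\[
\nm{|\Ncal|_{(k)}}\lesssim\eps k^3\tau^{-3/2}\Big(\nm{|\del w|_{(k+1)}}+\nm{\tau_+|f|_{(k+1)}}\Big)\lesssim\eps^2\tau^{-1}q(1+q)\Phi_k.
\]
The function $\Psi=(q+\delta^{-1})\Phi_k$ is comparable to $\rho_k\Phi_k$, and
\[
\tau\Psi'=\Big(-\frac q2+(1+\delta q)(1+q)\Big)\Phi_k\ge\delta q(1+q)\Phi_k.
\]
Thus $\Psi$ increases and $\nm{|\Ncal|_{(k)}}\lesssim\eps^2\Psi'$. At $\tau=k^4$, the previous step and \eqref{eq:switch} give $\nm{|(V,\del V)|_{(k)}}\lesssim\eps\Psi$. The energy estimate for $V$, started at that time, extends this bound to all $\tau\ge k^4$. We return to $v$ by \eqref{eq:switch}. The last claim follows from \eqref{eq:fplus}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Choose $\eps_0$ so that $C\eps_0\le1$. By induction, all the bounds of this section hold for every iterate. Let $e_i(t)$ be the standard energy norm of $(w^{i+1}-w^i,v^{i+1}-v^i)$. Since $(v^i,\del v^i,\del w^i)$ is uniformly bounded, $e_i(t)\lesssim\int_0^t(e_{i-1}+e_i)\di t'$. Hence $e_i\le C_T^{i+1}/i!$ on each interval $[0,T]$. The iterates converge to a global solution, which inherits their bounds by weak lower semicontinuity.

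General data in Theorem \ref{thm1} are limits of Schwartz data with $D_N\le\eps$. The corresponding solutions converge by the energy estimate for differences, and the bounds again pass to the limit.

The decay \eqref{eq:decay} is contained in \eqref{eq:wsharp} and Lemma \ref{lem:v}. In cases (A) and (B), \eqref{eq:poly} follows from the highest-order bounds, since $\omega\ge\tau^{-\delta}$ and $\omega_0\ge\tau^{-1/2-\delta}$. In case (C) it follows, at every order, from Proposition \ref{prop:gevrey} and \eqref{eq:Phi}. By \eqref{eq:Nint}, $V$ scatters in $H^N\times H^{N-1}$, and by \eqref{eq:vV} so does $v$. In case (C) these two estimates control derivatives of all orders.
\end{proof}

\section{Instability and Blow-up}\label{sec:inst}
\subsection{The background solution}
Fix $\theta\in S^1$. Let $\xi=(1,-\theta)$ and $p=P^{\alpha\beta}\xi_\alpha\xi_\beta$, and let $\Gamma$ be the ray $x=(t+\frac12)\theta$, $t\ge0$.

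\begin{lemma}\label{lem:back}
Let $\eps>0$, and let $\mathcal C\subset\RR^2$ be a nonempty open set invariant under positive dilations. There are $(c_0,c_1)\in\mathcal C$ and a solution $(\bar w,\bar v)$ given by Theorem \ref{thm2} with the following properties. Its data are radial and supported in the unit disc, with $D_k\le\eps k!^3$ for all $k$. Along $\Gamma$, as $t\to\infty$,
\begin{gather*}
\del_\alpha\bar w=c_0\xi_\alpha t^{-1/2}+O(t^{-3/4}),\\
\bar v=pc_0^2t^{-1}+O(t^{-5/4}),\qquad\del_\alpha\bar v=2pc_0c_1\xi_\alpha t^{-1}+O(t^{-5/4}).
\end{gather*}
Moreover $|\del^2\bar w|\lesssim\tau^{-1/2}$ and $|\del^2\bar v|\lesssim\tau^{-1}$ everywhere.
\end{lemma}
\begin{proof}
Let $g\ge0$ be a nonzero radial function of Gevrey class $2$, supported in $r\le1/8$. Let $W$ be the free wave with data $(0,g)$. Its Friedlander radiation field \cite[\S6.2]{Hormander} is the smooth function
\[
\mathcal F(q)=\frac1{2\sqrt2\,\pi}\int g(y)(q+\theta\cdot y)_+^{-1/2}\di y,
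\]
and $r^{1/2}\del_t^jW(r+q,r\theta)\to\mathcal F^{(j)}(q)$ as $r\to\infty$. We have $\mathcal F=0$ near $-1/4$ and $\mathcal F(1/4)>0$. By uniqueness for linear ODEs, no nontrivial combination of $\mathcal F'$ and $\mathcal F''$ vanishes on $[-1/4,1/4]$. So the vectors $(\mathcal F'(q),\mathcal F''(q))$, $|q|\le1/4$, span $\RR^2$.

Hence there is a combination $W_1$ of the waves $W(t+q+\frac12,x)$, $|q|\le1/4$, such that the limit of $r^{1/2}(\del_tW_1,\del_t^2W_1)$ along $\Gamma$ lies in $\mathcal C$. Its data are radial, of Gevrey class $2$, and supported in $r\le7/8$.

For small $\eta>0$, let $(\bar w,\bar v)$ be the solution with the data of $(\eta W_1,0)$. Each derivative of $\bar w-\eta W_1$ at $t=0$ is $O(\eta^2)$, and \eqref{eq:fplus} bounds its source with a factor $\eta^2$. Apply Proposition \ref{prop:wave} to $\bar w$, to $\bar w-\eta W_1$, and to their time derivatives. Along $\Gamma$ we get
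\[
r^{1/2}(\del_t\bar w,\del_t^2\bar w)=(c_0,c_1)+O(t^{-1/4}),
\]
where $(c_0,c_1)$ is within $O(\eta^2)$ of the limit for $\eta W_1$. So $(c_0,c_1)\in\mathcal C$ for small $\eta$. Good derivatives of $\bar w$ and $\del\bar w$ are $O(t^{-1})$. Thus $\del_\alpha\bar w=\xi_\alpha\del_t\bar w+O(t^{-1})$ and $\del_\alpha\del_\beta\bar w=\xi_\alpha\xi_\beta\del_t^2\bar w+O(t^{-1})$ on $\Gamma$.

Finally $\bar v=P(\del\bar w)+V$ and $V=\Box V+\Ncal$. By \eqref{eq:hess}, Lemma \ref{lem:v} and \eqref{eq:N}, both $V$ and $\del V$ are $O(t^{-2})$ on $\Gamma$. This gives the expansions. The bounds on second derivatives are part of \eqref{eq:wsharp} and Lemma \ref{lem:v}.
\end{proof}

From now on, constants may depend on the background solution.

\subsection{Growth of the highest-order energy}
\begin{proof}[Proof of Theorem \ref{thm3}]
Put $F_1=F^\alpha\xi_\alpha$ and $F_2=F^{\alpha\beta}\xi_\alpha\xi_\beta$. A quadratic form vanishing on the null cone is a multiple of the metric. So neither $p$ nor $(F_1,F_2)$ vanishes identically in $\theta$. These are trigonometric polynomials, so we may fix $\theta$ with $p\ne0$ and $(F_1,F_2)\ne0$. Apply Lemma \ref{lem:back} with
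\[
\mathcal C=\{c_0\ne0,\ F_1c_0+2F_2c_1>0\},
\]
and with data so small that $D_N\le\eps/2$. Consider the transport system
\begin{equation}\label{eq:transport}
(\del_t+\theta\cdot\nabla)A=aB,\qquad(\del_t+\theta\cdot\nabla)B=bA,
\end{equation}
where $a=F_1\bar v+F^{\alpha\beta}\xi_\alpha\del_\beta\bar v$ and $b=P^{\alpha\beta}\xi_\alpha\del_\beta\bar w$. On $\Gamma$,
\[
ta\to pc_0(F_1c_0+2F_2c_1),\qquad t^{1/2}b\to pc_0.
\]
So there are $t_1,c>0$ such that, on $\Gamma$ and for $t\ge t_1$, the functions $a,b$ have a common sign $\varsigma$ and $ab\ge c^2t^{-3/2}$. Take the solution along $\Gamma$ with $(A,B)(t_1)=(1,\varsigma)$, and let $\mathbf e$ be its value at $t=0$. For $t\ge t_1$,
\[
(\varsigma AB)'=|a|B^2+|b|A^2\ge2ct^{-3/4}\varsigma AB.
\]
Hence $|(A,B)(T)|\ge\exp(2cT^{1/4})$ for all large $T$.

Fix such a $T$. Solve \eqref{eq:transport} with data $\kappa\chi(x)\mathbf e$, where $\kappa>0$, $\chi\in C_c^\infty$ and $\|\chi\|=1$. If $\chi$ is supported close enough to $\theta/2$, then $\|(A,B)(T)\|\ge\frac\kappa2\exp(2cT^{1/4})$. Set
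\[
(w_\lambda,v_\lambda)=(\bar w,\bar v)+\lambda^{-N-1}\sin\big(\lambda(t-\theta\cdot x)\big)(A,B).
\]
As $\lambda\to\infty$, the data of the perturbation have $D_N\le C\kappa+o(1)$, with $C$ independent of $\chi$ and $T$. Fix $\kappa=\eps/(4C)$.

On $[0,T]$, the Cauchy data of $(w_\lambda,v_\lambda)$ are bounded in $H^{N+1}\times H^N$, uniformly in $\lambda$. When $(w_\lambda,v_\lambda)$ is inserted in \eqref{eq:sys}, the terms of size $\lambda^{-N}$ cancel by \eqref{eq:transport}. The remaining error is $O(\lambda^{-1})$ in $H^N$. Since $H^N$ is an algebra, we can apply the energy estimate and Gr\"onwall's inequality to the difference from the exact solution with the same data. For large $\lambda$, that solution exists on $[0,T]$ and is $O(\lambda^{-1})$ close to $(w_\lambda,v_\lambda)$ in $H^{N+1}\times H^N$. Using \eqref{eq:poly} for the background, we get
\[
\|\del(w,v)(T)\|_{H^N}\ge C^{-1}\kappa\exp(2cT^{1/4})-C(1+T)
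\]
for large $\lambda$, with $C$ independent of $T$. This exceeds $\exp(cT^{1/4})$ when $T$ is large.
\end{proof}

\subsection{The equations in a thin null strip}
We turn to \eqref{eq:blow}, for which $p=1$. Take the background of Lemma \ref{lem:back} with $c_0,c_1>0$ and $D_k\le\frac\eps2k!^3$. By uniqueness, radial data give radial solutions. Introduce
\[
u=\tfrac12(t-r)+\tfrac14,\qquad y=\tfrac12(t+r),\qquad\del_u=\del_t-\del_r,\qquad\del_y=\del_t+\del_r.
\]
The ray $\Gamma$ lies in $\{u=0\}$. For another radial solution $(w,v)$, the functions $\phi=r^{1/2}(w-\bar w)$ and $\psi=r^{1/2}(v-\bar v)$ satisfy
\begin{equation}\label{eq:phipsi}
\begin{aligned}
\phi_{uy}&=\tfrac1{4r^2}\phi+\del_t\bar v\,(\psi_u+\psi_y)+\tfrac14r^{-1/2}(\psi_u+\psi_y)^2,\\
\psi_{uy}&=\big(\tfrac1{4r^2}-1\big)\psi+\del_t\bar w\,(\phi_u+\phi_y)+\tfrac14r^{-1/2}(\phi_u+\phi_y)^2.
\end{aligned}
\end{equation}

Since $\sigma>3$, we can fix $\nu$ with $1/(\sigma-1)<\nu<1/2$. Let $\zeta(u)$ be of Gevrey class $1+1/\nu$, supported in $[0,1/8]$, and equal to $\exp(-u^{-\nu})$ for small $u>0$. At $t=0$ we prescribe
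\begin{equation}\label{eq:pert}
(\phi,\psi)=\kappa\zeta(u)\mathbf e,\qquad\del_t(\phi,\psi)=\tfrac12\kappa\zeta'(u)\mathbf e,
\end{equation}
where $\kappa\in\RR$, and $\mathbf e\in\RR^2$ is fixed in Lemma \ref{lem:lin}. Initially, then, $\del_u(\phi,\psi)=\kappa\zeta'\mathbf e$ and $\del_y(\phi,\psi)=0$. Since $1+1/\nu<\sigma$, the data of $(w,v)$ satisfy $D_k\le\eps k!^\sigma$ for all $k$ when $|\kappa|$ is small. \emph{We assume from now on that the solution is global for all small $|\kappa|$}, and we will reach a contradiction. By finite speed of propagation, $\phi=\psi=0$ for $u\le0$.

Fix $\beta\in(0,1/4)$ with $\nu(\frac12+2\beta)<\frac14$. For a large parameter $T$, set
\[
h=T^{-1/2-2\beta},\qquad\lambda=T^{3/4+\beta}.
\]
Then
\begin{equation}\label{eq:param}
h^{-\nu}+\lambda h=o(T^{1/4}).
\end{equation}
All constants below are independent of $T$. We work in the strip $0\le u\le h$, $1/4\le y\le2T$. Let $a_0=2c_0c_1$, $b_0=c_0$, and
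\begin{gather*}
X=(A,B)=\big(\sqrt{b_0}\,y^{1/4}\phi_u,\sqrt{a_0}\,\psi_u\big),\qquad Y=\big(\sqrt{b_0}\,y^{1/4}\phi_y,\sqrt{a_0}\,\psi_y\big),\\
\mu(y)=\sqrt{a_0b_0}\,y^{-3/4},\qquad J(A,B)=(B,A),\qquad\Ical X(y,u)=\int_0^uX(y,u')\di u'.
\end{gather*}
Then \eqref{eq:phipsi} becomes
\begin{equation}\label{eq:XY}
Y=\Ical S,\qquad\del_yX=S+\tfrac1{4y}(A,0),\qquad S=H\Ical X+M(X+Y)+\Qcal(X+Y).
\end{equation}
Here $H=\operatorname{diag}(\frac1{4r^2},\frac1{4r^2}-1)$ is bounded, and
\[
\Qcal(A,B)=(n_1B^2,n_2A^2),\qquad n_1\simeq y^{-1/4},\quad n_2\simeq y^{-1}.
\]
By Lemma \ref{lem:back}, the matrix $M$ satisfies
\begin{equation}\label{eq:M}
M=\begin{pmatrix}0&\sqrt{b_0/a_0}\,y^{1/4}\del_t\bar v\\ \sqrt{a_0/b_0}\,y^{-1/4}\del_t\bar w&0\end{pmatrix}=\mu J+O(y^{-1}).
\end{equation}
Indeed, this holds at $u=0$, and $M$ varies across the strip by $O(hy^{-3/4})=O(y^{-1})$.

In the rest of the paper, $|X|=|A|+|B|=\max(|A+B|,|A-B|)$. For $0<u'\le h$ and fixed $y$, define
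\[
\|X\|_{u'}=\max_{0\le u\le u'}e^{\lambda(u'-u)}|X(u)|.
\]
This norm dominates the supremum norm on $[0,u']$, and $\|\Ical X\|_{u'}\le\lambda^{-1}\|X\|_{u'}$.

Suppose that $\|X(y)\|_{u'}\le1$. For $u''\le u'$, the first equation of \eqref{eq:XY} gives
\[
\|Y\|_{u''}\lesssim\lambda^{-1}\big(\|X\|_{u''}+\|Y\|_{u''}+\|Y\|_{u''}^2\big).
\]
Since $Y$ vanishes at $u=0$, continuity in $u''$ yields $\|Y\|_{u'}\le\|X\|_{u'}$. Hence $Y=(1-\Ical M)^{-1}\Ical(H\Ical+M)X+O(\|X\|_{u'}^2)$. Substituting, we obtain in the norm $\|\cdot\|_{u'}$
\begin{equation}\label{eq:ODE}
\del_yX=\Lcal X+O(\|X\|_{u'}^2),\qquad\Lcal=M+\operatorname{diag}(\tfrac1{4y},0)+O(\lambda^{-1}).
\end{equation}
The linear operator $\Lcal(y)$ is of Volterra type, so it acts on each interval $[0,u']$, with uniform bounds. By \eqref{eq:M} and the choice of $\lambda$, there is $y_0$ independent of $T$ such that, for large $T$,
\begin{equation}\label{eq:L}
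\|\Lcal-\mu J\|_{\mathrm{op}}\le\mu/10\qquad\text{for }y_0\le y\le2T.
\end{equation}

\subsection{Growth of the perturbation}
Let $X^L=(A^L,B^L)$ correspond to the solution of the linear part of \eqref{eq:phipsi}, with data \eqref{eq:pert} for $\kappa=1$. It satisfies $\del_yX^L=\Lcal X^L$. Put
\[
m_\pm(y)=\|A^L\pm B^L\|_h,\qquad z=\|\zeta'\|_h\ge\exp(-h^{-\nu}).
\]
Maxima such as $m_\pm$ are locally Lipschitz in $y$, and differential inequalities for them are meant almost everywhere.

\begin{lemma}\label{lem:lin}
There is a vector $\mathbf e$, independent of $T$, such that for large $T$ we have $m_+(y_0)\ge z$ and
\[
\|X^L\|_h=m_+,\qquad m_+'\ge\tfrac9{10}\mu m_+\qquad\text{on }[y_0,T].
\]
\end{lemma}
\begin{proof}
The initial surface is joined to the strip by the triangle $\{t\ge0,\ y\le\frac14,\ u\le h\}$. There we integrate the equations from $t=0$ along both families of characteristics. These segments have length at most $h$, and the weight $e^{\lambda(h-u)}$ does not increase along them. So the weighted supremum $K$ of $(\phi,\psi)$ and its first derivatives satisfies $K\lesssim z+hK$. It follows that $(\phi_u,\psi_u)=\zeta'\mathbf e+O(hz)$ at $y=1/4$, in the norm $\|\cdot\|_h$.

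On $[1/4,y_0]$, the operator $\Lcal$ differs by $o(1)$, as $T\to\infty$, from the matrix $M(y,0)+\operatorname{diag}(\frac1{4y},0)$. The flow of this matrix is invertible and independent of $T$. We can therefore choose $\mathbf e$ so that $X^L(y_0)=(1,1)\zeta'+o(z)$. Then $m_+(y_0)\ge z$ and $m_-(y_0)=o(z)$.

We have $\|X^L\|_h=\max(m_+,m_-)$. As long as $m_-\le m_+$, \eqref{eq:L} gives
\[
m_+'\ge\tfrac9{10}\mu m_+,\qquad m_-'\le-\mu m_-+\tfrac1{10}\mu m_+.
\]
So $m_+-m_-$ increases, and $m_-\le m_+$ persists.
\end{proof}

Let $u_*\in(0,h]$ be a point where the maximum defining $m_+(T)$ is attained. By Lemma \ref{lem:lin} and \eqref{eq:param}, for some $c>0$,
\[
|(A^L+B^L)(T,u_*)|\ge\exp\big(cT^{1/4}-h^{-\nu}-\lambda h\big)\to\infty.
\]
We define $\kappa$, including its sign, by
\[
\kappa\,(A^L+B^L)(T,u_*)=T^{-3}.
\]
Then $\kappa\to0$ as $T\to\infty$. By our assumption, the corresponding solution is global for large $T$.

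\begin{lemma}\label{lem:nonlin}
For this $\kappa$ and large $T$, we have $\|X(T)\|_{u_*}\le2T^{-3}$ and $(A+B)(T,u_*)\ge\frac12T^{-3}$.
\end{lemma}
\begin{proof}
Let $\varrho(y)=|\kappa|e^{-\lambda(h-u_*)}m_+(y)$ and $E=X-\kappa X^L$. On $[y_0,T]$ we have $\|\kappa X^L\|_{u_*}\le\varrho\le\varrho(T)=T^{-3}$. Also $\|\kappa\zeta'\|_{u_*}\le\varrho(y_0)$.

Repeat the integration in the initial triangle, now for $u\le u_*$ and with the weight $e^{\lambda(u_*-u)}$. Then apply Gr\"onwall's inequality to \eqref{eq:ODE} on the fixed interval $[1/4,y_0]$. By continuity, the nonlinear solution stays of size $O(\varrho(y_0))$. Its difference from the linear solution has zero data and a quadratic source. Hence $\|E(y_0)\|_{u_*}\lesssim\varrho(y_0)^2$.

For $y\ge y_0$, as long as $\|E\|_{u_*}\le\varrho$, \eqref{eq:ODE} and \eqref{eq:L} give
\[
\frac{\mathrm d}{\mathrm dy}\|E\|_{u_*}\le\tfrac{11}{10}\mu\|E\|_{u_*}+C\varrho^2.
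\]
The function $\varrho^2\exp(-\frac{11}{10}\int_{y_0}^y\mu)$ increases, by Lemma \ref{lem:lin}. Therefore $\|E\|_{u_*}\lesssim y\varrho^2\le T^{-2}\varrho$. By continuity this holds up to $y=T$, and both claims follow.
\end{proof}

\subsection{Blow-up}
\begin{proof}[Proof of Theorem \ref{thm4}]
Set
\[
T'=T^{3/4+\beta/4},\qquad\ell=T^{-3/4-\beta/2},\qquad u_1=\max(0,u_*-\ell).
\]
We follow the solution for $T\le y\le T+T'$. In this range
\[
T^{-1}\le\ell=o(\mu),\qquad\ell T'=o(1),\qquad\mu T'\simeq T^{\beta/4},\qquad\lambda\ell=T^{\beta/2}.
\]

First we claim that, throughout this range,
\begin{equation}\label{eq:edge}
|\Ical X|+|Y|\lesssim T^{-10}\qquad\text{at }u=u_1.
\end{equation}
This is trivial if $u_1=0$. Otherwise $\|X(T)\|_{u_1}\le e^{-\lambda\ell}$, by Lemma \ref{lem:nonlin}. As long as $\|X\|_{u_1}\le T^{-10}$, this norm grows at a rate at most $2\mu$, by \eqref{eq:ODE} and \eqref{eq:L}. So it stays below $\exp(-T^{\beta/2}+CT^{\beta/4})\ll T^{-10}$. Since $\|Y\|_{u_1}\le\|X\|_{u_1}$, the claim follows.

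On $[u_1,u_*]$ we use one-sided bounds. Define
\[
U_+(y)=\max_{[u_1,u_*]}(A+B),\qquad U_-(y)=\max_{[u_1,u_*]}\max(-A,-B,0).
\]
By Lemma \ref{lem:nonlin}, $U_+(T)\ge\frac12T^{-3}$ and $U_-(T)\le4U_+(T)$. Consider the maximal subinterval of $[T,T+T']$, starting at $T$, on which
\begin{equation}\label{eq:cone}
U_+\ge\tfrac14T^{-3},\qquad U_-\le5U_+.
\end{equation}
There $|X|\le U_++4U_-\le21U_+$ on $[u_1,u_*]$. By \eqref{eq:edge}, also $|\Ical X|\lesssim\ell U_+$.

Let $Y_-$ be the maximum over $[u_1,u_*]$ of the negative parts of the components of $Y$. Integrate $\del_uY=S$ from $u_1$, and discard $\Qcal$, whose components are nonnegative. The entries of $M$ are positive and bounded, by \eqref{eq:M}. We get $Y_-\lesssim T^{-10}+\ell U_++\ell Y_-$, and so $Y_-\lesssim\ell U_+$. Now \eqref{eq:XY} and \eqref{eq:M} give, componentwise,
\[
\del_yX\ge\mu JX-C\ell U_+(1,1)+\Qcal(X+Y).
\]
At a point where $A+B=U_+$, the components of $X+Y$ have sum at least $U_+/2$. There the components of $\Qcal(X+Y)$ have sum at least $cT^{-1}U_+^2$. Therefore
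\begin{equation}\label{eq:riccati}
U_+'\ge(\mu-C\ell)U_++cT^{-1}U_+^2,\qquad U_-'\le\mu U_-+C\ell U_+.
\end{equation}
In particular $U_+$ increases, and $(U_-/U_+)'\le C\ell$. Since $\ell T'=o(1)$, both inequalities in \eqref{eq:cone} remain strict. So they hold on all of $[T,T+T']$.

By \eqref{eq:riccati}, $U_+'\ge\frac12\mu U_+$. For large $T$ this gives
\[
U_+(T+T'/2)\ge\tfrac12T^{-3}\exp(cT^{\beta/4})\ge T^2.
\]
But \eqref{eq:riccati} also gives $(1/U_+)'\le-cT^{-1}$. Hence
\[
0<\frac1{U_+(T+T')}\le T^{-2}-\frac{cT'}{2T}<0,
\]
a contradiction. So there are arbitrarily small $\kappa$ for which the data \eqref{eq:pert} give a solution with a finite maximal time of existence. By the continuation criterion, $(v,\del v,\del w)$ is unbounded as that time is approached.
\end{proof}

\begin{thebibliography}{99}\small
\setlength{\itemsep}{0pt}
\bibitem{Agemi} R. Agemi, Blow-up of solutions to nonlinear wave equations in two space dimensions, Manuscripta Math. 73 (1991).
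\bibitem{Alinhac} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, Invent. Math. 145 (2001).
\bibitem{BMM} J. Bedrossian, N. Masmoudi and C. Mouhot, Landau damping: paraproducts and Gevrey regularity, Ann. PDE 2 (2016).
\bibitem{Cheng} X. Cheng, Global well-posedness of a two dimensional wave-Klein-Gordon system with small non-compactly supported data, arXiv:2312.00821.
\bibitem{Dong} S. Dong, Global solution to the wave and Klein-Gordon system under null condition in dimension two, arXiv:2005.04767.
\bibitem{DMY} S. Dong, Y. Ma and X. Yuan, Asymptotic behavior of 2D wave--Klein-Gordon coupled system under null condition, arXiv:2202.08139.
\bibitem{DW} S. Dong and Z. Wyatt, Two dimensional wave--Klein-Gordon equations with semilinear nonlinearities, arXiv:2011.11990.
\bibitem{DuanMa} S. Duan and Y. Ma, Global solutions of wave-Klein-Gordon system in two spatial dimensions with strong couplings in divergence form, arXiv:2010.08951.
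\bibitem{Georgiev} V. Georgiev, Global solution of the system of wave and Klein-Gordon equations, Math. Z. 203 (1990).
\bibitem{Hormander} L. H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.
\bibitem{IS} M. Ifrim and A. Stingo, Almost global well-posedness for quasilinear strongly coupled wave-Klein-Gordon systems in two space dimensions, arXiv:1910.12673.
\bibitem{Katayama} S. Katayama, Global existence for coupled systems of nonlinear wave and Klein-Gordon equations in three space dimensions, Math. Z. 270 (2012).
\bibitem{K85} S. Klainerman, Global existence of small amplitude solutions to nonlinear Klein-Gordon equations in four space-time dimensions, Comm. Pure Appl. Math. 38 (1985).
\bibitem{K93} S. Klainerman, Remark on the asymptotic behavior of the Klein-Gordon equation in $\RR^{n+1}$, Comm. Pure Appl. Math. 46 (1993).
\bibitem{KS} S. Klainerman and T. Sideris, On almost global existence for nonrelativistic wave equations in 3D, Comm. Pure Appl. Math. 49 (1996).
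\bibitem{Lindblad} H. Lindblad, On the lifespan of solutions of nonlinear wave equations with small initial data, Comm. Pure Appl. Math. 43 (1990).
\bibitem{Ma} Y. Ma, Global solutions of nonlinear wave-Klein-Gordon system in two spatial dimensions: a prototype of strong coupling case, arXiv:2008.10023.
\bibitem{MV} C. Mouhot and C. Villani, On Landau damping, Acta Math. 207 (2011).
\bibitem{OTT} T. Ozawa, K. Tsutaya and Y. Tsutsumi, Global existence and asymptotic behavior of solutions for the Klein-Gordon equations with quadratic nonlinearity in two space dimensions, Math. Z. 222 (1996).
\bibitem{ST} J. Simon and E. Taflin, The Cauchy problem for non-linear Klein-Gordon equations, Comm. Math. Phys. 152 (1993).
\bibitem{Stingo} A. Stingo, Global existence of small amplitude solutions for a model quadratic quasi-linear coupled wave-Klein-Gordon system in two space dimension, with mildly decaying Cauchy data, arXiv:1810.10235.
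\bibitem{Zhang} Q. Zhang, Global solutions to quasilinear wave-Klein-Gordon systems in two space dimensions, arXiv:2312.03287.
\end{thebibliography}
\end{document}
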